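\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\ra}{\rangle}
\newcommand{\la}{\langle}
\newcommand{\C}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\mS}{\mathcal S}
\newcommand{\mW}{\mathcal W}
\newcommand{\mO}{\mathcal O}
\newcommand{\mH}{\mathcal H}
\newcommand{\mG}{\mathcal G}
\newcommand{\mD}{\mathcal D}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\oX}{\overline X}
\newcommand{\oF}{\overline F}
\newcommand{\tPhi}{\widetilde\Phi}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Res{\operatorname{Res}}
\newcommand\supp{\operatorname{supp}}
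\newcommand\Hom{\operatorname{Hom}}
\newcommand\Der{\operatorname{Der}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\diag{\operatorname{diag}}
\numberwithin{equation}{section}

\title[Schwartz functions and singularities]
{Schwartz functions on the basic affine space depend only on its singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the Braverman--Kazhdan Schwartz space of the basic affine space
of a quasi-split $p$-adic group by a Paley--Wiener theorem. We then prove that
the germs of Schwartz functions at a point of the affine closure are determined
by the analytic type of the singularity at that point.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}
\begin{itemize}
\item $F$ is a finite extension of $\mathbb Q_p$, with integers $\mO$,
  uniformizer $\varpi$ and a non-trivial additive character $\psi$. On a finite
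  extension $L$ we use $\psi_L=\psi\circ\Tr_{L/F}$.
\item Varieties and their sets of $F$-points are denoted by the same letters.
  The symbol $\mS_c$ stands for locally constant functions of compact support.
\item $G$ is a semisimple simply connected quasi-split group over $F$, and
  $B=TU$ is a Borel subgroup with opposite $B^{op}=TU^{op}$. The maximal split
  subtorus of $T$ is $T'$, the relative Weyl group is $W$, and $w_0$ is its
  longest element. We put $t^w=w^{-1}tw$.
\item $X=U\backslash G$ is the basic affine space, $[g]=Ug$, and
  $t\cdot[g]=[t^{-1}g]$. The group $G\times T$ acts unitarily on $L^2(X)$ by
  $\theta(g,t)f(x)=\delta_B^{1/2}(t)f(t\cdot xg)$. A function is
  \emph{smooth} if an open subgroup of $G$ fixes it.
\item $\oX=\operatorname{Spec}F[X]$ is the affine closure. A subset of $X$ is
  \emph{bounded} if its closure in $\oX$ is compact.
\end{itemize}

\subsection{The Schwartz space}
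A pinning of $G$ and the character $\psi$ give a non-degenerate character
$\Psi$ of $U^{op}$, and with it the Whittaker map
$$\mW(f)(t)=\int_{U^{op}}\theta(t)f([u])\Psi^{-1}(u)\,du,$$
which sends $\mS_c(X)$ onto $\mS_c(T)$. Gurevich and Kazhdan
\cite[Main Theorem]{GK}, extending the work of Gelfand and Graev on split groups,
constructed unitary operators $\Phi_w$, $w\in W$, on $L^2(X)$ such that
\begin{equation}\label{GK}
\Phi_{w_1}\Phi_{w_2}=\Phi_{w_1w_2},\qquad
\Phi_w\theta(g,t^w)=\theta(g,t)\Phi_w,\qquad
\mW(\Phi_wf)=w\cdot\mW(f).
\end{equation}
Here $(w\cdot\varphi)(t)=\varphi(t_wt^w)$ for certain $t_w\in T$. The last
identity is proved for $f$ in a subspace $\mS_0(X)\subset\mS_c(X)$, the common
kernel of finitely many Mellin transforms along coroots. The Schwartz space is
defined as in \cite{BK1}:
$$\mS(X)=\sum_{w\in W}\Phi_w(\mS_c(X)).$$

For $G=SL_2$ this is $\mS_c(F^2)$. In general the definition offers no test for
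membership. It also involves the group in an essential way, although
Schwartz spaces are expected to reflect nothing but the singularities
of the ambient variety. We address both points.

\subsection{Main Theorems}

\begin{Thm}\label{main:PW}
For $f\in L^2(X)$ the following conditions are equivalent.
\begin{enumerate}[(a)]
\item $f\in\mS(X)$.
\item Both $f$ and $\Phi_{w_0}f$ have bounded support.
\item $f$ is smooth, has bounded support, and $\mW(\theta(g)f)$ has compact
support in $T$ for every $g\in G$.
\end{enumerate}
For a bounded set $\Omega$, the space $\mH(\Omega)$ of all $f\in L^2(X)$ such that
$f$ and $\Phi_{w_0}f$ are supported in $\Omega$ is finite dimensional.

If $G$ is split, the pinning is defined over $\mO$ and $\psi$ has conductor
$\mO$, then $\mH(X\cap\oX(\mO))$ is the line spanned by the basic function of
\cite{BK1}.
\end{Thm}

No smoothness is assumed in (b), and only one Fourier transform occurs there.

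The \emph{germ} of a variety at an $F$-point will mean its local ring of
convergent power series over $F$. An isomorphism of germs induces a
homeomorphism between neighbourhoods of the two points. Our functions are
defined on dense open sets, and we identify two of them when they agree on a
dense open set. For $Y=\bA^n\times\oX$ put $\mS(Y)=\mS_c(F^n)\otimes\mS(X)$,
and let $\mS(Y)_y$ be the space of germs of these functions at $y\in Y$.

\begin{Thm}\label{main:sing}
Let $Y=\bA^n\times\oX$ and $Y'=\bA^{n'}\times\oX{}'$ be attached to two groups
$G$ and $G'$. For every isomorphism of germs $\phi:(Y,y)\to(Y',y')$ one has
$$\phi^*\big(\mS(Y')_{y'}\big)=\mS(Y)_y.$$
\end{Thm}

The map $\phi$ need not be algebraic or equivariant, and it need not respect the
open orbits. The group can therefore be forgotten.

\begin{Cor}\label{main:sheaf}
Consider the varieties $Z$ whose germs at all $F$-points are isomorphic to germs
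of varieties $\bA^n\times\oX$. There is a unique way to attach to each such $Z$
a sheaf of functions $\mS_Z$ on $Z(F)$ so that
\begin{enumerate}
\item for $Y=\bA^n\times\oX$, the compactly supported sections of $\mS_Y$
form $\mS(Y)$;
\item isomorphisms of germs induce isomorphisms of stalks.
\end{enumerate}
On the smooth locus $\mS_Z$ is the sheaf of locally constant functions, and
$u^*\mS_Z=\mS_{Z'}$ for every smooth morphism $u:Z'\to Z$. In particular, all
automorphisms of the variety $\oX$ preserve $\mS(X)$.
\end{Cor}

The proofs go as follows.
\begin{enumerate}
\item In rank one we find a difference operator $D_1$ for which $D_1\Phi_s$ has
a locally constant kernel vanishing near the origin (Section \ref{sec:rank1}).
\item Along a reduced word for $w$ this confines the support of a finite
difference of $\Phi_wf$ to a translate of a cone $wC$. Starting from
$\Phi_{w_0}f$ instead of $f$ confines it to a translate of $-wC$. The support is
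thus compact, and (a) follows from (b) (Section \ref{sec:PW}). Condition (c) is
treated in Section \ref{sec:Whit}.
\item Condition (b) survives restriction to Levi subgroups. This shows that
$\mS(X)$ is local, and reduces Theorem \ref{main:sing} to the vertex of $\oX$
(Section \ref{sec:local}).
\item We list generators for the vector fields on $\oX$. Each of them
integrates either to an automorphism that visibly preserves $\mS(X)$, or to a
flow that acts trivially on germs at the vertex. Artin approximation expresses
any automorphism tangent to the identity through these flows. Linear isomorphisms
are handled by a Levi decomposition (Section \ref{sec:sing}).
\end{enumerate}

\begin{Remark}
We do not define a Schwartz space for arbitrary singularities. Neither
$L$-monoids nor other parabolic subgroups are treated here.
\end{Remark}

\section{On the space $\mS(X)$}

Braverman and Kazhdan \cite{BK1} introduced $\mS(X)$ for split groups. They
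showed that its elements have bounded support and determined the spherical and
the Iwahori-fixed vectors. Their proof of bounded support is adapted in Section
\ref{sec:PW}, and Lemma \ref{null} is a version of their Nullstellensatz argument
for spherical vectors. Both \cite{BK1} and \cite{GK} leave open the description
of the whole space.

Locality was proposed as a basic property of Schwartz spaces in
\cite[\S5]{BK2}. The idea that these spaces are governed by singularities is
developed in \cite{Sak}, \cite{BNS} and \cite{Ngo}; in equal characteristic it is
supported by the interpretation of basic functions through arc spaces. For
maximal parabolic subgroups, Getz, Hsu and Leslie \cite{GHL} defined a Schwartz
space by the poles of Mellin transforms. For classical groups and $G_2$, Hsu
\cite{Hsu} proved that it is local and computed its germs at the origin, which is
then the only boundary point. He also characterized the archimedean
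Schwartz space by locality and Fourier invariance. Hsu and Yao \cite{HY} construct
Schwartz spaces on $L$-monoids spectrally. All these descriptions use the group
action. For us locality is an intermediate step.

Two of our statements have algebraic relatives. Condition (c) is close in spirit
to the description of differential operators on $X$ by Whittaker reduction in
\cite{GiK}. Lemma \ref{fields} is related to the generators of $F[T^*X]$ found
in \cite{GR} and to the study of semi-invariant vector fields in \cite{AZ}; we
prove what we need directly.

\section{Groups of rank one}\label{sec:rank1}

Let $G_1$ be $\Res_{L/F}SL_2$ or $\Res_{L/F}SU_3$. We recall from
\cite[\S\S3--4]{GK} the transform $\Phi=\Phi_s$. In both cases $X_1$ lies in an
$L$-vector space $V_1$ with a bilinear form $\la\cdot,\cdot\ra$, and we fix a norm
on $V_1$. Bounded subsets of $X_1$ have finite volume. Put
$$\hat f(y)=\int_{X_1}f(x)\psi_L(\la y,x\ra)\,dx,\qquad
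\sigma f(x)=f(\varpi^{-1}x).$$

\subsection{$G_1=SL_2$}
Here $V_1=L^2$ is a symplectic plane, $X_1=V_1-0$ via $[g]\mapsto(0,1)g$, and
$\Phi f=\hat f$. One has $\mS(X_1)=\mS_c(V_1)$. With $t(u)=\diag(u,u^{-1})$, we set
$$D_1=1-\sigma,\qquad\text{where }\ \sigma=|\varpi|_L\,\theta(t(\varpi))^{-1}.$$

\subsection{$G_1=SU_3$}
Let $E/L$ be the quadratic extension defining $SU_3$ and $\chi$ its character.
Now $V_1=E^3$, the form is the trace of the Hermitian form, and $X_1$ is the set of
non-zero isotropic vectors. There is a constant $\gamma$ such that for
$f\in\mS_c(X_1)$
\begin{equation}\label{su3}
\Phi f(y)=\gamma\int_{L}\hat f(uy)\,\psi_L(u^{-1})\chi(u)\,du.
\end{equation}
The integral converges absolutely, and $\Phi f$ has bounded support
(\cite[\S4]{GK}, based on \cite{GK2}). With $t(u)=\diag(u,1,u^{-1})$ for
$u\in L^\times$, we set
$$D_1=(1-\sigma)\big(1-\chi(\varpi)|\varpi|_L^{-1}\sigma\big),
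\qquad\text{where }\ \sigma=|\varpi|_L^2\,\theta(t(\varpi))^{-1}.$$

\subsection{The kernel of $D_1\Phi$}

\begin{Lem}\label{kernel}
There is a locally constant function $\kappa$ on $L$, vanishing near $0$, such that
$$D_1\Phi f(y)=\int_{X_1}f(x)\kappa(\la y,x\ra)\,dx$$
for all $f\in L^2(X_1)$ of bounded support. Consequently:
\begin{enumerate}
\item there is $c>0$ such that if $f$ is supported in $\|x\|\le r$, then
$D_1\Phi f$ is supported in $\|y\|\ge c/r$;
\item $D_1\Phi$ preserves $\mS_c(X_1)$.
\end{enumerate}
\end{Lem}

\begin{proof}
By density we may take $f\in\mS_c(X_1)$. For $SL_2$ put $\kappa_1=\psi_L$. For
$SU_3$, a change of variable in \eqref{su3} gives
$$\big(1-\chi(\varpi)|\varpi|_L^{-1}\sigma\big)\Phi f(y)=\int_L\hat f(uy)m(u)\,du,$$
where $m(u)=\gamma\chi(u)\big(\psi_L(u^{-1})-\psi_L(\varpi^{-1}u^{-1})\big)$. The
function $m$ is bounded and vanishes for large $u$, so
$\kappa_1(z)=\int_L\psi_L(zu)m(u)\,du$ is locally constant on $L$. In both cases
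$\kappa(z)=\kappa_1(z)-\kappa_1(\varpi^{-1}z)$ has the required properties.
Part (1) follows, and (2) follows from (1) because $\Phi f$ is smooth and has
bounded support.
\end{proof}

\begin{Lem}\label{similitude}
Let $h$ be a bijection of $V_1$, semilinear for an $F$-automorphism $\iota$ of $L$,
with $\la hx,hy\ra=m\,\iota(\la x,y\ra)$ for some $m\in L^\times$. Then
$\Phi(f\circ h)(y)=c\,\Phi f(m^{-1}hy)$, where $c>0$ and $c=1$ if $m=1$.
In particular $h$ preserves $\mS(X_1)$.
\end{Lem}

\begin{proof}
The map $h$ multiplies the measure on $X_1$ by a constant, equal to $1$ if $m=1$.
As $\psi_L\circ\iota=\psi_L$, the formula holds with $\hat f$ in place of $\Phi f$.
For $SU_3$ the character $\chi$ is attached to the discriminant of $V_1$, so
$\chi\circ\iota=\chi$, and we apply \eqref{su3}.
\end{proof}

\section{Quasi-split groups}

\subsection{The affine closure}
Over $\oF$, let $\alpha_i$ be the simple roots and $\omega_i$ the fundamental
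weights. We use the following standard facts \cite{VP}. The ring $R=\oF[X]$ is
the direct sum, over dominant $\lambda$, of the irreducible $G$-modules
$R_\lambda=\{h: h(t\cdot x)=\lambda(t)h(x)\}$, and the $R_{\omega_i}$ generate it.
The variety $\oX$ is normal, and $\oX-X$ has codimension at least two. Let
$\Delta_i\in R_{\omega_i}$ be the $U^{op}$-invariant element with
$\Delta_i([1])=1$.

The simple relative root rays $a$ correspond to Galois orbits of indices $i$. Let
$V_a$ be the $F$-form of $\bigoplus_{i\in a}R_{\omega_i}^*$. Then $\oX$ is a closed
cone in $V_G=\bigoplus_aV_a$. We write $p_a:\oX\to V_a$ for the projections.

For a simple ray $a$, the pinning identifies the corresponding subgroup $G_a$ of
rank one with a group $G_1$. We say that $a$ is of type $SL_2$ or $SU_3$
accordingly. The space $X$ is fibred by the translates $X_ag$ of the basic affine
space $X_a$ of $G_a$. By definition $\Phi_{s_a}$ is the operator $\Phi$ applied in
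every fibre \cite[\S6]{GK}.

\begin{Lem}\label{canonical}
An isomorphism $G\to G'$ taking $U$ to $U'$ identifies $\mS(X)$ with $\mS(X')$.
\end{Lem}

\begin{proof}
After conjugating by an element of $U'$ we may assume that the maximal tori
correspond. It remains to see that $\mS(X)$ does not depend on the pinning. Two
identifications $G_1\simeq G_a$ differ by a field automorphism and conjugation by a
diagonal similitude. Such an automorphism acts on $X_1$ by a map $h$ as in Lemma
\ref{similitude}. So $\Phi_{s_a}$ changes only by a factor in $\C^\times\theta(T)$.
But $\mS(X)$ is the smallest space that contains $\mS_c(X)$ and is stable under $T$
and all $\Phi_{s_a}$.
\end{proof}

\subsection{Valuations}
Define $\nu:T\to X_*(T')\otimes\bR$ by
$\la\lambda,\nu(t)\ra=\operatorname{val}\lambda(t)$ for all characters $\lambda$.
Let $K$ be the stabilizer of a special vertex in the apartment of $T'$. By the
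Iwasawa decomposition, $\nu(t\cdot[k])=\nu(t)$ for $k\in K$ extends $\nu$ to a
proper map on $X$.

For any root ray $b$, let $b^\vee\in X_*(T')$ be the sum of the coroots of the
absolute roots that restrict to the indivisible root in $b$. For simple $b$ this is
the cocharacter $t(u)$ of Section \ref{sec:rank1}. The positive $b^\vee$ span the
closed cone
$$C=\{v:\la\omega_i,v\ra\ge0\text{ for all }i\}.$$
It contains no line, and $w_0C=-C$. For $i\in a$, the difference between
$-\log\|p_a(x)\|$ and a fixed positive multiple of $\la\omega_i,\nu(x)\ra$ is
bounded. Hence $\Omega\subset X$ is bounded if and only if $\nu(\Omega)$ lies in a
translate of $C$. We abbreviate $\nu(\supp f)$ to $\nu(f)$.

\subsection{The operators $D_b$}
For simple $a$, the operator $D_1$ in the fibres $X_ag$ is a polynomial $D_a$ in
$\theta(a^\vee(\varpi))^{-1}$. Transport by $W$ defines $D_b$ for all rays $b$, with
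$\Phi_wD_b=D_{wb}\Phi_w$. Each $D_b$ is a product of factors
\begin{equation}\label{factor}
1-z\,\theta(b^\vee(\varpi))^{-1},\qquad 0<|z|<1.
\end{equation}
Summing geometric series, we see that $D_b$ is invertible on $L^2(X)$ and that
\begin{equation}\label{shift}
\nu(D_b^{\pm1}f)\subset\nu(f)+\mathbb Z_{\ge0}\,b^\vee.
\end{equation}
Put
$$D(w)=\prod_{b>0,\ w^{-1}b<0}D_b,\qquad \tPhi_w=D(w)\Phi_w,\qquad
D=\prod_{b>0}D_b=D(w)D(ww_0).$$
If $s=s_a$ and $l(sw)>l(w)$, then $\tPhi_{sw}=D_a\Phi_s\tPhi_w$.

\section{The Paley--Wiener theorem}\label{sec:PW}

\begin{Prop}\label{support}
\begin{enumerate}
\item The operator $\tPhi_w$ preserves $\mS_c(X)$.
\item For every $\lambda\in X_*(T')\otimes\bR$ there is $\lambda_w$ such that
$f\in L^2(X)$ and $\nu(f)\subset\lambda+C$ imply
$\nu(\tPhi_wf)\subset\lambda_w+wC$.
\end{enumerate}
\end{Prop}

\begin{proof}
Part (1) follows from Lemma \ref{kernel}(2). For (2) we use induction on the length.
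Let $s=s_a$ and $l(sw)>l(w)$, so that $a^\vee\in wC$. It suffices to find a
constant $c$ such that
\begin{equation}\label{step}
\nu(f)\subset\lambda+wC\quad\Longrightarrow\quad
\nu(D_a\Phi_sf)\subset c\,a^\vee+s(\lambda+wC).
\end{equation}

The preimage under $\nu$ of a line parallel to $a^\vee$ is a union of fibres $X_ag$,
so we may assume that $\nu(f)$ lies on one such line. The line meets $\lambda+wC$ in
a half-line. Thus $\nu(f)\subset\mu+\bR_{\ge0}a^\vee$ for some
$\mu\in\nu(T)\cap(\lambda+wC)$. We claim that
$$\nu(D_a\Phi_sf)\subset c\,a^\vee+s(\mu+\bR_{\ge0}a^\vee),$$
which implies \eqref{step}. By the $T$-equivariance in \eqref{GK} we may assume
$\mu=0$. Then $f$ lives on the fibres $X_ak$ with $k\in K$. On these fibres $\nu$ is,
up to a bounded error, a positive multiple of $-\log\|\cdot\|\,a^\vee$. So the claim
is Lemma \ref{kernel}(1).
\end{proof}

For $f\in\mS_c(X)$, the function $\Phi_wf=D(w)^{-1}\tPhi_wf$ has bounded support by
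part (1) and \eqref{shift}. Since $\mS(X)$ is stable under $\Phi_{w_0}$, this
proves that (a) implies (b). The two converse implications rest on the next lemma.

\begin{Lem}\label{null}
Let $f\in L^2(X)$. If $D^N\Phi_wf\in\mS_c(X)$ for some $N$ and all $w$, then
$f\in\mS(X)$.
\end{Lem}

\begin{proof}
View the operators $P_w=\Phi_w^{-1}D^N\Phi_w=\prod_{b>0}D_{w^{-1}b}^N$ as elements
of the group algebra of $X_*(T')$, where $\lambda$ acts by $\theta(\lambda(\varpi))$.
Given a character $\zeta$ of $X_*(T')$, choose $w$ so that
$|\zeta(w^{-1}b^\vee)|\ge1$ for all $b>0$. By \eqref{factor}, $P_w(\zeta)\ne0$. The
Nullstellensatz gives $1=\sum_w Q_wP_w$ with $Q_w$ in the group algebra. Therefore
$f=\sum_wQ_w\Phi_w^{-1}(D^N\Phi_wf)\in\mS(X)$.
\end{proof}

\begin{Prop}\label{finite}
For bounded $\Omega$, the space $\mH(\Omega)$ is finite dimensional and is contained
in $\mS(X)$. In particular (b) implies (a).
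\end{Prop}

\begin{proof}
We may take $\Omega=\nu^{-1}(\lambda+C)$. Then $\mH(\Omega)$ is a closed $K$-stable
subspace of $L^2(X)$. For $f\in\mH(\Omega)$ we have
\begin{equation}\label{twoways}
D\Phi_wf=D(ww_0)\,\tPhi_wf=D(w)\,\tPhi_{ww_0}(\Phi_{w_0}f).
\end{equation}
By Proposition \ref{support}, $\nu(D\Phi_wf)$ lies both in a translate of $wC$ and
in a translate of $ww_0C=-wC$. The translates depend only on $\lambda$ and $w$.
Hence all the functions $D\Phi_wf$ are supported in one compact set
$\Omega_1\subset X$, independent of $f$.

Next let $f\in\mH(\Omega)$ be $K$-finite, hence smooth, and put $h=Df$. We show that
$h$ is fixed by an open subgroup that does not depend on $f$. For a simple
reflection $s=s_a$ put $h_a=D_a^{-1}D\Phi_sf$. By \eqref{shift}, $h_a$ is supported
in a bounded set independent of $f$. As $s$ permutes the positive rays other than
$a$, we have $h=D_a\Phi_sh_a$. So Lemma \ref{kernel} gives
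$$h([mg])=\int_{X_a}h_a(xg)\,\kappa(\la[m],x\ra)\,dx,\qquad m\in G_a,\ g\in G.$$

Choose a compact set $\mG=K\mG\subset G$ whose image in $X$ contains $\Omega_1$. For
$g\in\mG$ the integration is over a fixed bounded subset of $X_a$. Since $\kappa$ is
locally constant, there is an open subgroup $J_a\subset K\cap G_a$, independent of
$f$, such that $h([mg])=h([g])$ for $m\in J_a$ and $g\in\mG$. The same then holds for
$m$ in the closed subgroup $J\subset K$ generated by all the $J_a$. The Lie algebras
of the $G_a$ generate $\Lie G$, so $J$ is open. As $\mG$ is compact,
$K'=K\cap\bigcap_{g\in\mG}g^{-1}Jg$ is open as well. We obtain $h(xk)=h(x)$ for
$x\in\supp h$ and $k\in K'$, so $K'$ fixes $h$.

Thus $D$ embeds the $K$-finite vectors of $\mH(\Omega)$ into the finite dimensional
space of $K'$-invariant functions supported in $\Omega_1$. These vectors are dense,
so $\mH(\Omega)$ is finite dimensional and consists of smooth functions. Hence
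$D\Phi_wf\in\mS_c(X)$ for all $f\in\mH(\Omega)$, and Lemma \ref{null} applies.
\end{proof}

\subsection{The basic function}
Assume the hypotheses of the last part of Theorem \ref{main:PW} and take $K=G(\mO)$.
Then $X\cap\oX(\mO)=\nu^{-1}(C)$ and $\nu^{-1}(0)=[K]$. The basic function of
\cite{BK1} is $c_0=D^{-1}1_{[K]}$.

\begin{Prop}
One has $\mH(\nu^{-1}(C))=\C c_0$.
\end{Prop}

\begin{proof}
Let $s=s_a$. The function $D_a^{-1}1_{[K]}$ equals $1_{\mO^2}$ on each fibre $X_ak$
and vanishes on the other fibres, so $\Phi_s$ fixes it. Since $\Phi_s$ commutes with
$DD_a^{-1}$, it fixes $c_0$. By \eqref{shift}, $c_0\in\mH(\nu^{-1}(C))$.

Conversely, let $f$ lie in this space. Now $\kappa$ vanishes on $\varpi\mO$, so
\eqref{step} holds with $c=0$, and $\lambda_w=0$ when $\lambda=0$. The rays $b$
occurring in $D(ww_0)$ have $b^\vee\in wC$, and those in $D(w)$ have
$b^\vee\in-wC$. By \eqref{twoways}, $\nu(D\Phi_wf)\subset wC\cap-wC=\{0\}$.

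With $h$ and $h_a$ as above, $h$ is supported on $[K]$, and on each fibre $X_ak$ the
function $h_a$ is supported in $\mO^2$. Hence $\Phi_sh_a=D_a^{-1}h$ is constant on
$\mO^2$, and it agrees with $h$ on primitive vectors. So $h([mk])=h([k])$ for
$m\in G_a(\mO)$ and $k\in K$. The groups $G_a(\mO)$ generate $K$, whence $h=Df$ is a
multiple of $1_{[K]}$.
\end{proof}

\section{The Whittaker map}\label{sec:Whit}

Orbits of the unipotent group $U^{op}$ in $\oX$ are closed. So if $f$ is smooth and
has bounded support, the integrand defining $\mW(f)(t)$ has compact support.
Moreover $\Delta_i(t\cdot[u])=\omega_i(t)$, so $\nu(\supp\mW(f))$ lies in a translate
of $C$. The map $\mW$ intertwines $\theta(t)$ with translation by $t$.

\begin{Lem}\label{Wequiv}
The identity $\mW(\Phi_wf)=w\cdot\mW(f)$ holds for all $f\in\mS_c(X)$. In particular
(a) implies (c).
\end{Lem}

\begin{proof}
By the definition of $\mS_0(X)$, a product of operators $1-z\theta(t)$ with
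$\nu(t)\ne0$ maps $\mS_c(X)$ into $\mS_0(X)$. By \eqref{GK}, the difference of the
two sides is killed by a product of the same form. A function on $T$ killed by
$1-z\theta(t)$, $z\neq0$, has support stable under $t^{\pm1}$. If the image of this
support lies in a translate of $C$, it must be empty.
\end{proof}

For a character $\chi$ of $T$, let $I(\chi)$ be the largest quotient of $\mS_c(X)$
on which $T$ acts by $\chi$. It is the normalized principal series of $\chi^{-1}$,
and $\mW$ induces a non-zero functional $\mW_\chi$ on it. We call $\chi$ regular if
its stabilizer in $W$ is trivial.

\begin{Lem}\label{generic}
If $\chi$ is regular and $D(\chi)\ne0$, then $\mW_\chi$ is non-zero on every non-zero
subrepresentation of $I(\chi)$.
\end{Lem}

\begin{proof}
We use two facts from \cite[\S\S6.3--6.4]{Cas}. Every irreducible subquotient of
$I(\chi)$ is a quotient of $I(\chi')$ for some $\chi'\in W\chi$. For regular $\chi$,
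the space $\Hom_G(I(\chi'),I(\chi))$ is one dimensional.

So an irreducible $\pi\subset I(\chi)$ is the image of every non-zero map
$I(\chi')\to I(\chi)$, for a suitable $\chi'$. For a suitable $w$, the endomorphism
$D\Phi_w$ of $\mS_c(X)$ induces a map $I(\chi')\to I(\chi)$. Its composition with
$\mW_\chi$ is non-zero, by Lemma \ref{Wequiv} and because $D(\chi)\ne0$. Hence its
image is $\pi$, and $\mW_\chi|_\pi\ne0$.
\end{proof}

\begin{Prop}
Condition (c) implies (a).
\end{Prop}

\begin{proof}
Let $f$ satisfy (c), and let $K'$ be an open normal subgroup of $K$ fixing $f$. Put
$$A=\C[T/(T\cap K')],\qquad M=\mS_c(X)^{K'}.$$
The spectrum $\fX$ of $A$ is a finite union of complex tori. The $A$-module $M$ is
free of finite rank on each of them, and its fibre at $\chi$ is $I(\chi)^{K'}$. The
Mellin transform identifies $L^2(X)^{K'}$ with the square integrable sections over
the unitary characters. We regard $\mW_g=\mW\circ\theta(g)$ as an $A$-linear map
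$M\to A$. Its value at $\chi$ is $\mW_\chi\circ\theta(g)$.

By Lemma \ref{generic} the maps $\mW_g$ have no common kernel. Finitely many of them,
$\mW_{g_1},\dots,\mW_{g_n}$, then already have none. So there are $m_j\in M$ and a
non-zero-divisor $c\in A$ with
$$cm=\sum_j\mW_{g_j}(m)\,m_j\qquad\text{for all }m\in M.$$
Write $f$ as the sum of its restrictions to the fibres of $\nu$. For each $g$ and $t$
only finitely many of them contribute to $\mW_g(f)(t)$. So the identity holds for
$m=f$ too. By hypothesis $\mW_g(f)\in A$, and we get $cf\in M$.

Fix $w$ and put $c_w=\Phi_wc\Phi_w^{-1}\in A$. Then $m=c_wD\Phi_wf=D\Phi_w(cf)$ lies
in $M$, and Lemma \ref{Wequiv} gives $\mW_g(m)\in c_wA$ for all $g$. The Mellin
transform of $D\Phi_wf$ is the rational section $m/c_w$. On a component of $\fX$
write it in lowest terms as $m'/c'$, and let $\mD$ be an irreducible component of
$\{c'=0\}$. For $\chi$ in a dense open subset of $\mD$, the vector $m'(\chi)$ is
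non-zero and is killed by all $\mW_\chi\circ\theta(g)$. By Lemma \ref{generic},
either $D$ vanishes on $\mD$, or $\mD$ is fixed pointwise by a non-trivial element
of $W$.

In the second case $\mD$ is a component of an algebraic subgroup of $\fX$. Its
unitary points are then Zariski dense in $\mD$ and form a real hypersurface in the
unitary characters. Near one of them at which $m'\ne0$, the section $m'/c'$ is not
square integrable. This contradicts $f\in L^2(X)$.

Therefore all poles lie in $\{D=0\}$, so $D^N\Phi_wf\in M$ for large $N$. We conclude
by Lemma \ref{null}.
\end{proof}

This completes the proof of Theorem \ref{main:PW}.

\section{Locality}\label{sec:local}

Let $I$ be a set of simple rays. Denote by $G_I$ the derived group of the standard
Levi subgroup, by $X_I\subset X$ its basic affine space, and by $N_I^{op}$ the
opposite unipotent radical. Let $T^I\subset T$ be generated by the simple coroots
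outside $I$, and put $Z_I=T^IN_I^{op}$. Multiplication gives an isomorphism
\begin{equation}\label{chart}
\oX_I\times Z_I\simeq\{x\in\oX:\Delta_i(x)\ne0\text{ for all $i$ outside }I\}.
\end{equation}
Indeed, both sides are normal and affine, and they contain $X_I\times Z_I$ with
complement of codimension at least two. If $I=\{a:p_a(x)=0\}$, then a translate of
$x$ by $G(F)$ lies in $\{0\}\times Z_I$. In particular $X$ is dense in $\oX$.

\begin{Prop}\label{local}
\begin{enumerate}
\item In the chart \eqref{chart} one has
$$\mS_c(Z_I)\cdot\mS(X)\subset\mS(X_I)\otimes\mS_c(Z_I)\subset\mS(X).$$
\item $\mS(X)$ is stable under multiplication by locally constant functions on $\oX$.
\end{enumerate}
\end{Prop}

\begin{proof}
For $w$ in the Weyl group of $G_I$, the operator $\Phi_w$ acts along the fibres
$X_Ig$ as the corresponding transform for $G_I$. This gives the second inclusion
in (1).

Let $f\in\mS(X)$ and put $f_g(y)=f(yg)$ for $y\in X_I$. As $f$ is smooth, the map
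$g\mapsto f_g$ is locally constant, and $f_g\in L^2(X_I)$ by the Fubini theorem.
Every Fourier transform of $f_g$ has the form $(\Phi_wf)_g$, so it has bounded
support. By Theorem \ref{main:PW}(b), $f_g\in\mS(X_I)$. This gives the first
inclusion.

On the compact closure of $\supp f$, a locally constant function is a linear
combination of products of functions $\varphi\circ p_a$ with $\varphi\in\mS_c(V_a)$.
After subtracting a constant and decomposing further, we may assume that $\varphi$ is
supported in a small neighbourhood of a non-zero vector. After a translation by $G$,
we may assume that the $\Delta_i$, $i\in a$, do not vanish there. Let $I$ be the
complement of $a$. In the chart \eqref{chart}, the function $\varphi\circ p_a$ depends
only on the coordinate in $Z_I$, and $(\varphi\circ p_a)f$ is supported over a compact
subset of $Z_I$. So (2) follows from (1).
\end{proof}

\section{Singularities}\label{sec:sing}

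By Proposition \ref{local} it suffices to prove Theorem \ref{main:sing} for $y=0$ and
$y'=0$. The Schwartz space of a product of groups is the tensor product of the
Schwartz spaces. Factors $\Res_{L/F}SL_2$ can therefore be absorbed into the affine
space, and we assume that there are none. So $Y=V_0\times\oX$ is a cone spanning
$V=V_0\oplus V_G$, where $V_0$ is a vector space, and similarly for $Y'$.

\begin{Prop}\label{tangent}
An automorphism of the germ $(Y,0)$ whose differential is the identity preserves
$\mS(Y)_0$.
\end{Prop}

\begin{Prop}\label{linear}
A linear isomorphism $V\to V'$ taking $Y$ onto $Y'$ identifies $\mS(Y)$ with
$\mS(Y')$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{main:sing} and Corollary \ref{main:sheaf}]
Each of $Y$, $Y'$ is its own tangent cone at $0$. Hence the differential $d\phi$ takes
$Y$ onto $Y'$. Apply Proposition \ref{linear} to $d\phi$ and Proposition
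\ref{tangent} to $(d\phi)^{-1}\phi$. This proves the theorem.

By Proposition \ref{local}(2), $\mS(Y)$ is the space of compactly supported sections
of a sheaf with stalks $\mS(Y)_y$. By the theorem, the sheaves obtained on $Z(F)$
from different charts agree. At a smooth point we may use a chart with $G=1$. On
germs at $F$-points a smooth morphism is a projection $Z\times\bA^d\to Z$, which
gives the compatibility with pull-back.
\end{proof}

The rest of the section is devoted to the two propositions.

\subsection{Some automorphisms of $Y$}
The $F$-simple factors of $G$ of absolute type $A_2$ are $\Res_{L/F}SL_3$ and
$\Res_{L/F}SU_3$. For such a factor, the affine closure is the isotropic cone in a
six dimensional quadratic space $Q$ over $L$.

Let $a$ be a simple ray of type $SL_2$ and let $h\in V_a^*$. On a fibre
$X_ag\simeq L^2-0$ the function $h$ is $F$-linear, so
$h(yg)=\Tr_{L/F}\la y,\eta_h(g)\ra$ for a unique $\eta_h(g)\in L^2$. The formula
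$$\tau_h(yg)=(y+\eta_h(g))g$$
defines an action of the vector group $V_a^*$ on the vector bundle with fibres $L^2g$.
The ring of regular functions on this bundle is $F[X]$, so $V_a^*$ acts on $\oX$.

\begin{Lem}\label{groups}
Each of the following groups acts on $Y$ and preserves $\mS(Y)$, and every element of
$\mS(Y)$ has an open stabilizer in it:
\begin{enumerate}
\item $G\times T$, and $V_0$ acting by translations;
\item $SO(Q)$, for each factor $\Res_{L/F}SU_3$ of $G$;
\item $V_a^*$, for each simple ray $a$ of type $SL_2$.
\end{enumerate}
The linear groups $GL(V_0)$ and $\Hom(V_G,V_0)$ also preserve $\mS(Y)$.
\end{Lem}

\begin{proof}
Case (1) is clear. In case (2) the group acts smoothly on $\mS_c(X_1)$ and commutes
with $\Phi$ by Lemma \ref{similitude}. In case (3) we have
$$f\circ\tau_{-h}=\Phi_{s_a}\big(\psi(h)\cdot\Phi_{s_a}f\big).$$
This lies in $\mS(X)$ by Proposition \ref{local}(2). It equals $f$ for small $h$,
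because $\Phi_{s_a}f$ has bounded support. The last assertion also follows from
Proposition \ref{local}(2).
\end{proof}

\subsection{Vector fields}
Since $\oX$ is normal and $\oX-X$ has codimension at least two, $\Der R$ is the space
of regular vector fields on $X_{\oF}$. A field has \emph{weight} $\mu$ if it maps
$R_\lambda$ to $R_{\lambda+\mu}$ for all $\lambda$. Its \emph{degree}, for the
grading of the cone, is then $\sum_i\la\mu,\alpha_i^\vee\ra$.

For a positive absolute root $\alpha$, let $\ell_\alpha$ be the field on the open cell
$[B^{op}]$ generating the flow $[b]\mapsto[\exp(\varepsilon e_{-\alpha})b]$. Put
$n_i(\alpha)=1$ if $\alpha=\alpha_i$. Otherwise let $n_i(\alpha)$ be the largest $n$
such that $\alpha-n\alpha_i$ is a root. Define
$$\xi_\alpha=\prod_i\Delta_i^{n_i(\alpha)}\cdot\ell_\alpha.$$
This field has weight $\mu_\alpha=\sum_in_i(\alpha)\omega_i-\alpha$.

\begin{Lem}\label{fields}
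The fields $\xi_\alpha$ are regular on $X$. If $\fd_\alpha$ denotes the $G$-module
generated by $\xi_\alpha$, then $\Lie T$ and the $\fd_\alpha$ generate the $R$-module
$\Der R$.
\end{Lem}

\begin{proof}
By complete reducibility, it is enough to show that every regular
$U^{op}$-invariant field is a combination of $\Lie T$ and the $\xi_\alpha$ with
coefficients polynomial in the $\Delta_i$. We may assume that the field is an
eigenvector for both the left and the right action of $T$. On the open cell it is then
a Laurent monomial in the $\Delta_i$ times either an element of $\Lie T$ or some
$\ell_\alpha$.

The complement of the cell is the union of the divisors $\Delta_i=0$. Non-zero
elements of $\Lie T$ vanish nowhere on $X$. So it remains to show that $\ell_\alpha$
has a pole of order exactly $n_i(\alpha)$ along $\Delta_i=0$. Being
$B^{op}$-semi-invariant, the field can be tested on a curve transversal to the open
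$B^{op}$-orbit in this divisor. In the subgroup $SL_2$ attached to $\alpha_i$ take
$$g(z)=\begin{pmatrix}0&-1\\1&z\end{pmatrix}=
\begin{pmatrix}1&-z^{-1}\\0&1\end{pmatrix}\begin{pmatrix}z^{-1}&0\\1&z\end{pmatrix},
\qquad\Delta_i([g(z)])=z.$$
Identify the tangent space at $[g]$ with $\Lie G/\Lie U$ by left multiplication on
$g$. The value of $\ell_\alpha$ at $[g(z)]$ is then the class of
$\exp(-z^{-1}\operatorname{ad}e_{\alpha_i})\,e_{-\alpha}$. Its pole has order
$n_i(\alpha)$.
\end{proof}

\begin{Lem}\label{generators}
The module $\Der F[Y]$ is generated by the Lie algebras of the groups in Lemma
\ref{groups}(1)--(3), together with a finite dimensional $T$-stable space $\fs$ of
fields on $\oX$. Every weight of $\fs$ restricts to $T'$ as a non-zero sum of
restrictions of fundamental weights. In particular, $\fs$ lies in positive degrees.
\end{Lem}

\begin{proof}
We go through the modules $\fd_\alpha$. If $\alpha$ is not simple, the formula for
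root strings shows that $\la\mu_\alpha,\alpha_i^\vee\ra$ is the largest $n$ such that
$\alpha+n\alpha_i$ is a root. So $\mu_\alpha$ is dominant, and it vanishes only when
$\alpha$ is the highest root of a simple factor. In that case $e_{-\alpha}$ is central
in $\Lie U^{op}$, and $\xi_\alpha$ is the field of right translation by $e_{-\alpha}$.
Thus $\fd_\alpha\subset\Lie G$. The other non-simple $\alpha$ are put into $\fs$.

Let $\alpha=\alpha_i$ with $i\in a$. Then $\xi_\alpha=\Delta_i\ell_\alpha$ has weight
$\omega_i-\alpha_i$. Suppose that $a$ is of type $SL_2$. Over $\oF$ and for
$h=\Delta_i$ one has $\eta_h(b)=\pm\Delta_i([b])(1,0)$ for $b\in B^{op}$, so the
derivative of $\tau_h$ is $\pm\xi_\alpha$. Hence $\bigoplus_{i\in a}\fd_{\alpha_i}$ is
the Lie algebra of $V_a^*$.

Suppose that $a$ is of type $SU_3$. Then $i$ is a middle node of a diagram $A_{2n}$,
and its neighbour $i'$ is Galois conjugate to it. If $n>1$ and $j$ is the other
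neighbour, the weight is $\omega_{i'}-\omega_i+\omega_j$. It has the same restriction
to $T'$ as $\omega_j$, and we put $\fd_\alpha$ into $\fs$. If $n=1$, the degree is
zero. Then $\fd_\alpha$ consists of linear fields tangent to the quadric, so it lies
in $\Lie SO(Q)+\Lie T$.

The sum of the modules put into $\fs$ is Galois stable, hence defined over $F$.
\end{proof}

For $\xi\in\fs$ define $\exp\xi$ by $z\circ\exp\xi=\sum_n\xi^n(z)/n!$ for linear
coordinates $z$. The polynomial $\xi^n(z)$ has order at least $n+1$, its degree is
$O(n)$, and its coefficients are at most $(c\|\xi\|)^n$ for a constant $c$. So for
bounded $\xi$ the series converges on a fixed neighbourhood of $0$. For small $\xi$ it
converges on any given bounded set.

\begin{Lem}\label{small}
Let $f\in\mS(Y)$ and let $\xi$ range over a bounded subset of $\fs$. For
$y\in V_0\times X$ close enough to $0$, the point $(\exp\xi)(y)$ lies in $V_0\times X$
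and $f((\exp\xi)(y))=f(y)$.
\end{Lem}

\begin{proof}
The coordinate in $V_0$ does not move, so we suppress it. Write $y=t\cdot[k]$ with
$k\in K$, and decompose $\xi=\sum\xi_\mu$ by weights. Comparing the series term by
term gives
$$(\exp\xi)(t\cdot[k])=t\cdot(\exp\xi^t)([k]),\qquad \xi^t=\sum_\mu\mu(t)\xi_\mu\in\fs.$$
As $y\to0$, all $\la\omega_i,\nu(t)\ra$ tend to $+\infty$, so $\xi^t\to0$ by Lemma
\ref{generators}. Let $K'$ be an open subgroup fixing $f$. As $[K]$ is compact, we
eventually have $(\exp\xi^t)([k])\in[k]K'$ for all $k$. Then $(\exp\xi)(y)\in yK'$.
\end{proof}

\subsection{Proof of Proposition \ref{tangent}}
Choose homogeneous bases in the Lie algebras of Lemma \ref{groups}(1)--(3) and list
them as $\xi_1,\dots,\xi_m$. Let $\xi_{m+1},\dots,\xi_n$ be a homogeneous basis of
$\fs$, and let $d_k\ge-1$ be the degree of $\xi_k$. Put
$$e'(u,x)=\exp(u_m\xi_m)\cdots\exp(u_1\xi_1)(x),\qquad
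e(u,x)=\exp\Big(\sum_{k>m}u_k\xi_k\Big)\big(e'(u,x)\big).$$
For $k\le m$ and $d_k\ne0$ the flow of $\xi_k$ is polynomial. Hence $e$ and $e'$ are
analytic near $(u^0,0)$ for every $u^0\in F^n$ with $u^0_k=0$ when $d_k\le0$.

Let $\phi$ be the given automorphism. We first solve
\begin{equation}\label{solve}
\phi(x)=e(u(x),x)\qquad\text{on }Y
\end{equation}
in formal power series $u_k(x)$ of order at least $1-d_k$. In the expansion of
$e(u,x)$, the coefficient of $u_{k_1}\cdots u_{k_r}$ is homogeneous in $x$ of degree
$1+d_{k_1}+\dots+d_{k_r}$. After substitution this term has order at least $1+r$. The
terms with $r\le1$ are $x+\sum u_k\xi_k(x)$.

Let $\fm$ be the maximal ideal at $0$. Suppose that \eqref{solve} holds modulo
$\fm^{N+1}$, where $N\ge1$; for $N=1$ we take $u=0$. Both sides map $Y$ to $Y$ and
are tangent to the identity. So the part of degree $N+1$ of their difference is a
derivation of $F[Y]$ of degree $N$. By Lemma \ref{generators} it equals
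$\sum v_k\xi_k$, with $v_k$ homogeneous of degree $N-d_k$. Replacing $u$ by $u+v$
changes the terms with $r\ge2$ only in order at least $N+2$. Hence \eqref{solve} now
holds modulo $\fm^{N+2}$. In the limit we obtain a formal solution. Let $u^0$ be its
constant term.

Artin's theorem \cite[Theorem 1.2]{Art} says that, over a valued field of
characteristic zero, a formal solution of a system of analytic equations can be
approximated to any order by a convergent one. Write \eqref{solve} as a system on $V$,
with unknowns $u-u^0$ and the multipliers of the equations of $Y$. We obtain a
convergent solution $u(x)$ that agrees with the formal one modulo $\fm^2$.

Let $f\in\mS(Y)$. By Lemma \ref{groups}, the function $f'=f\circ e'(u^0,\cdot)$ lies
in $\mS(Y)$, and $f\circ e'(u,\cdot)=f'$ for $u$ near $u^0$. The map
$x\mapsto e'(u(x),x)$ is tangent to the identity, so it is an automorphism of the
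germ. Therefore, for $x$ in a dense open subset of a small neighbourhood of $0$, both
$e'(u(x),x)$ and $e'(u^0,x)$ lie in $V_0\times X$, where $f$ is locally constant. For
these $x$, Lemma \ref{small} gives
$$f(\phi(x))=f\big(e'(u(x),x)\big)=f'(x).$$
So $\phi^*\mS(Y)_0\subset\mS(Y)_0$. The same applies to $\phi^{-1}$. \qed

\subsection{Proof of Proposition \ref{linear}}
Write $G=G^\flat\times\prod_jG_j$, where the $G_j$ are the $F$-simple factors of
absolute type $A_2$, with quadratic spaces $Q_j$. Let $H$ be the identity component of
the stabilizer of $Y$ in $GL(V)$. Its Lie algebra is the degree zero part of
$\Der F[Y]$. Let $H_0\subset H$ be the reductive subgroup generated by $GL(V_0)$, by
$G^\flat\times(T\cap G^\flat)$, and by the connected similitude groups of the $Q_j$.

No node of the Dynkin diagram is isolated, so all $\fd_\alpha$ have non-negative
degree. The proof of Lemma \ref{generators} now shows that $\Lie H=\Lie H_0+\fn$. Here
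$\fn$ is the sum of $\Hom(V_G,V_0)$ and the Lie algebras of those groups $V_a^*$, with
$a$ in $G^\flat$, that have degree zero.

Let $2\rho^\vee$ be the sum of the positive coroots. Consider the central cocharacter
of $H_0$ that has weight $-1$ on $V_0$, weight $0$ on the $Q_j$, and weight
$\la\omega_i,2\rho^\vee\ra$ on $R_{\omega_i}^*$ for $i$ in $G^\flat$. If
$\fd_{\alpha_i}$ has degree zero, then $\omega_i-\alpha_i=\omega_l-\omega_i$ for a
neighbour $l$, and $\fd_{\alpha_i}$ maps $R_{\omega_l}^*$ to $R_{\omega_i}^*$. Outside
types $A_1$ and $A_2$ one has
$$\la\omega_l-\omega_i,2\rho^\vee\ra=\la\omega_i,2\rho^\vee\ra-2>0.$$
So $\fn$ strictly lowers weights. It follows that $H_0$ is a Levi subgroup of $H$, and
that the unipotent radical has Lie algebra $\fn$. The $F$-points of this radical are
generated by $\Hom(V_G,V_0)$ and by groups $V_a^*$. They preserve $\mS(Y)$ by Lemma
\ref{groups}.

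Let $\phi:V\to V'$ be the given isomorphism. In characteristic zero, Levi subgroups
are conjugate under the $F$-points of the unipotent radical
\cite[Proposition 5.1]{BS}. We may therefore assume that $\phi H_0\phi^{-1}=H_0'$.

The space $V_0$ consists of all translations that preserve $Y$, since it is the degree
$-1$ part of $\Der F[Y]$. The space $V_G$ is its unique $H_0$-stable complement. The
summands of $V_G$ attached to the $F$-simple factors of $G$ are the subspaces on which
the individual $F$-simple factors of $[H_0,H_0]$ act non-trivially. So $\phi$ respects
these decompositions, and $\mS(Y)$ is the corresponding tensor product. This reduces
us to the case where $V_0=0$ and $G$, $G'$ are $F$-simple. Then $G$ has absolute type
$A_2$ exactly when $V$ is irreducible under $[H_0,H_0]$, so the two groups are of this
type simultaneously.

Suppose that they are not of type $A_2$. Then $[H_0,H_0]=G$, so $\phi G\phi^{-1}=G'$,
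and $\phi$ takes the open orbit to the open orbit. After composing with an element of
$G'$ we may assume that $\phi([1])=[1]$. Then $\phi$ is induced by an isomorphism
$G\to G'$ taking $U$ to $U'$, and Lemma \ref{canonical} applies.

Suppose that they are of type $A_2$. The field $L$ is the commutant of $[H_0,H_0]$, so
$\phi:Q\to Q'$ is semilinear for an isomorphism $L\to L'$. It preserves the cones, so
it is a similitude and preserves the discriminant. The discriminant determines the
group. By Lemma \ref{canonical} we may thus assume that $G=G'$ and that $\phi$ is an
$L$-linear similitude of $Q$. For $SU_3$ we conclude by Lemma \ref{similitude}.

For $SL_3$ one has $Q=N\oplus N^*$ with $N=L^3$. The two groups $V_a^*$ are the
unipotent radicals of the stabilizers of $N$ and $N^*$ in $SO(Q)$. The group they
generate preserves $\mS(X)$, and it acts transitively on unordered pairs of
complementary maximal isotropic subspaces. So we may assume that $\phi$ preserves
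$\{N,N^*\}$. Then $\phi$ normalizes $G$, and the argument for the other types applies.
\qed

\begin{thebibliography}{GHL}

\bibitem[Art]{Art} M.~Artin, \emph{On the solutions of analytic equations},
Invent. Math. 5 (1968), 277--291.

\bibitem[AZ]{AZ} R.~Avdeev and V.~Zhgoon, \emph{Root subgroups on horospherical
varieties}, arXiv:2312.03377.

\bibitem[BS]{BS} A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en
cohomologie galoisienne}, Comment. Math. Helv. 39 (1964), 111--164.

\bibitem[BNS]{BNS} A.~Bouthier, B.~C.~Ng\^o and Y.~Sakellaridis, \emph{On the formal
arc space of a reductive monoid}, Amer. J. Math. 138 (2016), 81--108.

\bibitem[BK1]{BK1} A.~Braverman and D.~Kazhdan, \emph{On the Schwartz space of the
basic affine space}, Selecta Math. 5 (1999), 1--28.

\bibitem[BK2]{BK2} A.~Braverman and D.~Kazhdan, \emph{$\gamma$-functions of
representations and lifting}, Geom. Funct. Anal., Special Volume, Part I (2000),
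237--278.

\bibitem[Cas]{Cas} W.~Casselman, \emph{Introduction to the theory of admissible
representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[GHL]{GHL} J.~R.~Getz, C.-H.~Hsu and S.~Leslie, \emph{Harmonic analysis on
certain spherical varieties}, arXiv:2103.10261.

\bibitem[GiK]{GiK} V.~Ginzburg and D.~Kazhdan, \emph{Differential operators on $G/U$
and the Gelfand--Graev action}, Adv. Math. 403 (2022).

\bibitem[GR]{GR} V.~Ginzburg and S.~Riche, \emph{Differential operators on $G/U$ and
the affine Grassmannian}, J. Inst. Math. Jussieu 14 (2015), 493--575.

\bibitem[GK]{GK} N.~Gurevich and D.~Kazhdan, \emph{Fourier transforms on the basic
affine space of a quasi-split group}, arXiv:1912.07071.

\bibitem[GK2]{GK2} N.~Gurevich and D.~Kazhdan, \emph{Fourier transform on a cone and
the minimal representation of even orthogonal group}, arXiv preprint, 2023.

\bibitem[Hsu]{Hsu} C.-H.~Hsu, \emph{Asymptotics of Schwartz functions},
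arXiv:2112.02403.

\bibitem[HY]{HY} C.-H.~Hsu and H.~Yao, \emph{Schwartz spaces on $L$-monoids:
non-Archimedean}, arXiv:2607.28507.

\bibitem[Ngo]{Ngo} B.~C.~Ng\^o, \emph{Hankel transform, Langlands functoriality and
functional equation of automorphic $L$-functions}, Jpn. J. Math. 15 (2020), 121--167.

\bibitem[Sak]{Sak} Y.~Sakellaridis, \emph{Spherical varieties and integral
representations of $L$-functions}, Algebra Number Theory 6 (2012), 611--667.

\bibitem[VP]{VP} E.~B.~Vinberg and V.~L.~Popov, \emph{On a class of quasihomogeneous
affine varieties}, Math. USSR Izv. 6 (1972), 743--758.

\end{thebibliography}

\end{document}
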